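\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\ii{{\rm i}}
\def\per{\operatorname{per}}
\def\Gr{\operatorname{Gr}}
\def\conv{\operatorname{conv}}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Generic Torelli for Hori--Vafa mirrors]{A generic Torelli theorem for Hori--Vafa mirrors via tropical periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a generic Torelli theorem, in every dimension, for affine hypersurfaces $Z_f\subset(\C^*)^n$ of positive geometric genus and for the open Calabi--Yau varieties $uv=f$. We assume only that the lattice points of the Newton polytope generate the lattice. The graded-polarized mixed Hodge structure on $H^n((\C^*)^n,Z_f)$, with a finite set of root classes, determines a very general $f$ among all nondegenerate Laurent polynomials. Under a mild condition on the polytope the root classes are not needed.
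\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Affine hypersurfaces and Hori--Vafa mirrors}

Let $n\geq2$, $d=n-1$ and $T=(\C^*)^n$. Let $\Delta\subset\R^n$ be an $n$-dimensional lattice polytope and $A=\Delta\cap\Z^n$. Consider a Laurent polynomial
\[
f(z)=\sum_{a\in A}x_az^a
\]
with Newton polytope $\Delta$. For each face $Q$ of $\Delta$, the terms of $f$ on $Q$ form a polynomial $f_Q$, which cuts out a hypersurface $Z_Q$ in a quotient torus $T_Q$ of dimension $\dim Q$. We call $f$ \emph{nondegenerate} if every $Z_Q$ is smooth as a scheme, and we write $Z_f=Z_\Delta$.

The open Calabi--Yau variety
\[
Y_f=\{uv=f(z)\}\subset\C^2\times T
\]
is the Hori--Vafa mirror \cite{HIV} of the toric Calabi--Yau orbifolds obtained by triangulating $\Delta$. Its middle cohomology is described by the mixed Hodge structure
\[
H(f)=H^n(T,Z_f;\Z)/\text{torsion}.
\]
Indeed, the Leray spectral sequence of $Y_f\to T$ gives $H^{n+1}(Y_f)\cong H^n(T,Z_f)(-1)$. The variation formed by the $H(f)$ was computed by Batyrev \cite{Bat} and Stienstra \cite{St}, and it is the B-model of local mirror symmetry \cite{KM}.

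The Torelli problem asks whether this Hodge structure determines the variety. For log Calabi--Yau surfaces it was solved by Gross, Hacking and Keel \cite{GHK}. In higher dimension a Torelli theorem is expected, see \cite[Conjecture 1.1]{Lutz}, but few cases are known. In this paper we treat the varieties $Y_f$ for all $n$.

\subsection{Recovering a Laurent polynomial from its periods}

For each polytope we fix a graded polarization of the variation $H(f)$; any choice will do. \emph{Very general} means outside a countable union of locally closed analytic subsets of positive codimension.

\begin{definition}
Two Laurent polynomials are \emph{equivalent} if one is obtained from the other by a translation of $T$, an element of $GL_n(\Z)$, and multiplication by a nonzero scalar and a monomial.
\end{definition}

An edge of $\Delta$ of lattice length $m\geq2$ gives a root system of type $A_{m-1}$ in the homology of $Z_f$ (Definition \ref{def:roots}). We call its elements \emph{roots}. The set of roots is preserved by parallel transport, and it is empty if all edges are primitive. Write
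\[
A=S\sqcup I,
\]
where $S$ is the set of lattice points on the edges of $\Delta$, vertices included. Our main result is the following.

\begin{theorem}\label{main}
Assume that $\Delta$ has an interior lattice point and that $A$ affinely generates $\Z^n$. Let $f$ be very general with Newton polytope $\Delta$. Let $f'$ be any nondegenerate Laurent polynomial, with any $n$-dimensional Newton polytope $\Delta'\subset\R^n$, and let
\[
\psi:H(f)\to H(f')
\]
be an isomorphism of graded-polarized integral mixed Hodge structures. Suppose that at least one of the following holds.
\begin{enumerate}
\item[(a)] $\psi$ induces a bijection between the two sets of roots.
\item[(b)] $I$ affinely generates $\Z^n$, and $\conv(I)$ has an interior lattice point.
\end{enumerate}
Then $f$ and $f'$ are equivalent. In particular $\Delta\cong\Delta'$, $Z_f\cong Z_{f'}$ and $Y_f\cong Y_{f'}$.
\end{theorem}

Condition (b) involves only $\Delta$. It holds, for example, for polynomials of degree at least $n+1$ in $n\geq3$ variables. If neither (a) nor (b) holds, the conclusion can fail (Remark \ref{mutation}).

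Parallel transport preserves both the polarization and the roots. We therefore obtain a statement in the form considered in \cite{Lutz}.

\begin{corollary}
Let $\Delta$ and $f$ be as in Theorem \ref{main}. Suppose that parallel transport along a path of nondegenerate polynomials with Newton polytope $\Delta$ induces an isomorphism of mixed Hodge structures $H^{n+1}(Y_f)\to H^{n+1}(Y_{f'})$. Then $Y_f\cong Y_{f'}$.
\end{corollary}

\subsection{Relations to tropical geometry and the mirror map}

Near a large complex structure limit, the periods of $\frac{dz_1}{z_1}\wedge\dots\wedge\frac{dz_n}{z_n}$ give the local mirror map \cite{CKYZ,St,DK11}. The series that occur are those which Passare and Rullg\aa rd \cite{PR} attach to the complement components of an amoeba.

Proving a generic Torelli theorem at a boundary point is a classical idea, see \cite{Usui,Voi99,HK}. The difficulty is that when $f$ approaches such a limit, $f'$ could a priori acquire arbitrary singularities. The first ingredient of our proof rules this out. In \emph{any} degeneration, the monodromy of a period is constrained by the orders of growth of the coefficients (Theorem \ref{tropical}). This forces $f'$ to approach a large complex structure limit too.

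The second ingredient is global. The same constraint, together with an estimate of Hodge norms, shows that the coefficients of $f'$ off the edges are polynomials in those of $f$ (Theorem \ref{polynomial}). This turns an equality of leading terms into an exact equality of mirror maps, and the polytope is then read off from their Taylor coefficients.

\subsection{Comparison with related results}

Lutz \cite{Lutz} proved a generic Torelli theorem for log Calabi--Yau threefold pairs with a toric model whose one-dimensional centers are rational curves, for isomorphisms given by parallel transport. There the weight three part of the cohomology vanishes. In Theorem \ref{main} the dimension and the geometric genus of $Z_f$ can be arbitrarily large, and $Y_f$ and $Y_{f'}$ are not assumed to be deformation equivalent. On the other hand, our conclusion concerns the open variety and not a chosen compactification.

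For compact hypersurfaces, generic Torelli theorems are due to Donagi \cite{Don} and Voisin \cite{Voi99,Voi22} in projective space, and to Donagi and Tu \cite{DT} in certain weighted projective spaces. They rest on the Jacobian ring and come with numerical conditions on the degree. For general Newton polytopes the results we know of are infinitesimal \cite{Bat,Gie}. Our argument does not reconstruct the Jacobian ring, and case (a) needs no lower bound on the size of $\Delta$. It applies equally to families with a single modulus.

\subsection{Future directions}

We do not treat polytopes without interior lattice points, and we do not know whether the theorem holds for every nondegenerate $f$. It would also be interesting to decide whether, without (a) and (b), the polynomials $f$ and $f'$ are always related by mutations in the sense of \cite{ACGK}.

\subsection{Organization of the paper}

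Section \ref{sec:hodge} recalls the Hodge theory of affine hypersurfaces. Section \ref{sec:trop} studies periods in degenerating families. Section \ref{sec:corr} spreads $\psi$ out over an algebraic correspondence and shows that this correspondence is polynomial. Section \ref{sec:match} proves Theorem \ref{main}. The two appendices contain an estimate of Hodge norms and an elementary lemma on factorials.

\section{Mixed Hodge structures, periods and roots}\label{sec:hodge}

\subsection{The Hodge and weight filtrations}

Fix $n+1$ affinely independent vertices of $\Delta$, and let $A^*$ be their complement in $A$. After translating and rescaling, we may assume that $x_a=1$ at these vertices. Let $U\subset\C^{A^*}$ be the open set of nondegenerate polynomials normalized in this way. Its dimension $r=|A|-n-1$ is the rank of the lattice of relations
\[
L=\Big\{\ell\in\Z^A:\ \sum\ell_a=0,\ \sum\ell_aa=0\Big\},
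\]
and the projection $L_\Q\to\Q^{A^*}$ is an isomorphism. The $Z_f$ form a topological fibre bundle over $U$, and the $H(f)$ form an admissible variation of mixed Hodge structure \cite{SZ,Sai}. Put
\[
\Omega=\frac{dz_1}{z_1}\wedge\dots\wedge\frac{dz_n}{z_n},\qquad \omega_a=\operatorname{Res}_{Z_f}\frac{z^a\Omega}{f}.
\]
Since $\Omega$ restricts to zero on $Z_f$, it defines a class $[\Omega]\in H(f)_\C$. Let $PH(f)$ be the cokernel of $H^d(T;\Q)\to H^d(Z_f;\Q)$, and let $Q(a)$ be the smallest face containing $a$.

\begin{proposition}\label{batyrev}
Let $f\in U$.
\begin{enumerate}
\item $H(f)$ has rank $n!\operatorname{vol}(\Delta)$, and there is an exact sequence
\[
0\to PH(f)\to H(f)_\Q\to H^n(T;\Q)\to0 .
\]
The Hodge types $(p,q)$ of $PH(f)$ satisfy $0\leq p,q\leq d$. Thus $PH(f)=W_{2d}H(f)$ and $F^nH(f)=\C[\Omega]$.
\item The $\omega_a$ with $a\in A^*$ form a basis of $F^dPH(f)$.
\item For $1\leq k\leq d$, the $\omega_a$ with $\dim Q(a)\geq k+1$ form a basis of $F^d\cap W_{2d-k}$. In particular the $\omega_a$ with $a\in I$ form a basis of $F^d\cap W_{2d-1}$.
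\item For $1\leq k\leq d$, iterated residues give a morphism
\[
\Gr^W_{2d-k}PH(f)\to\bigoplus_{\dim Q=k+1}W_kH^k(Z_Q)(k-d)
\]
which is bijective on $F^d$. If $\dim Q(a)=k+1$, it sends $\omega_a$, up to sign, to the form on $Z_{Q(a)}$ defined in the same way from $f_{Q(a)}$.
\end{enumerate}
\end{proposition}

\begin{proof}
See \cite{DKh,Bat,St}. The two filtrations are also described in \cite[\S4]{KM}.
\end{proof}

\subsection{Periods and roots}

Let $V(f)$ be the kernel of $H_d(Z_f;\Z)\to H_d(T;\Z)$. As $Z_f$ is affine of dimension $d$, the group $V(f)$ is free and $H_n(Z_f)=0$. So there is an exact sequence
\[
0\to H_n(T)\to H_n(T,Z_f)\xrightarrow{\partial}V(f)\to0 ,
\]
and $V(f)_\Q$ is dual to $PH(f)$.

\begin{definition}
The \emph{period} of $\delta=\partial\gamma\in V(f)$ is
\[
\per(\delta)=\exp\Big((2\pi\ii)^{-d}\int_\gamma\Omega\Big)\in\C^*.
\]
It does not depend on the choice of $\gamma$.
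\end{definition}

When $f$ varies with velocity $\dot f$, the boundary of $\gamma$ moves along a vector field $\xi$ with $\xi(f)=-\dot f$. The derivative of $\int_\gamma\Omega$ is $\int_\delta\iota_\xi\Omega$. Hence
\begin{equation}\label{derivative}
\nabla[\Omega]=-\sum_{a\in A^*}\omega_a\,dx_a,\qquad
d\log\per(\delta)=-(2\pi\ii)^{-d}\sum_{a\in A^*}\Big(\int_\delta\omega_a\Big)dx_a .
\end{equation}
By Proposition \ref{batyrev}(2), the local period maps on $U$ are immersions.

Let $E$ be an edge with consecutive lattice points $a_0,\dots,a_m$. There are monomial coordinates $(u,y_1,\dots,y_d)$ on $T$, with $u=z^{a_1-a_0}$, in which
\[
z^{-a_0}f=x_{a_m}\prod_{i=1}^m(u-\rho_i)+(\text{terms divisible by }y_1\cdots y_d).
\]
The $\rho_i$ are distinct and nonzero, so they extend to holomorphic solutions $u=\rho_i(y)$ of $f=0$ near $y=0$. Let $\epsilon_i$ be the class of the small torus $\{(\rho_i(y),y):|y_1|=\dots=|y_d|=\varepsilon\}$ in $Z_f$.

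\begin{definition}\label{def:roots}
The \emph{roots} of $f$ are the classes $\epsilon_i-\epsilon_j\in V(f)$ with $i\neq j$, for all edges $E$.
\end{definition}

Integrating first over $u$ and then applying Cauchy's formula, we get, for a suitable orientation of the tori,
\begin{equation}\label{rootperiod}
\per(\epsilon_i-\epsilon_j)=\rho_i/\rho_j .
\end{equation}

\begin{remark}\label{mutation}
The following standard mutation shows that (a) and (b) cannot both be dropped. For general $b,c\in\C$ let
\[
f=\frac{1+z}{w}+b+\Big(1+\frac cz\Big)w,\qquad
f'=\frac1w+b+(1+z)\Big(1+\frac cz\Big)w .
\]
The Newton polygons are a parallelogram and a triangle. These polynomials are the restrictions of $v+b+(1+c/z)w$ to the tori $\{w\neq0\}$ and $\{v\neq0\}$ in the surface $\{vw=1+z\}\subset\C^2\times\C^*$. The complement of each torus is an affine line, on which the function has one simple zero. A line has no cohomology relative to a point, so the Gysin sequence gives $H(f)\cong H(f')$. The graded pieces have ranks $2,1,1$, so their polarizations agree after rescaling.
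\end{remark}

\section{Asymptotics of periods via tropical geometry}\label{sec:trop}

\subsection{Dominant monomials and the mirror map}

We call $a\in A$ \emph{dominant} for $f$ if the convex set
\[
\Big\{p\in\R^n:\ |x_a|e^{\langle a,p\rangle}>\sum_{b\neq a}|x_b|e^{\langle b,p\rangle}\Big\}
\]
is nonempty. Vertices of $\Delta$ are always dominant. For $p$ in this set, the torus $\{\log|z_i|=p_i\}$ defines a class $T_a\in H_n(T\setminus Z_f)$ which does not depend on $p$. Put
\[
\Lambda_a=\{\ell\in L\setminus0:\ \ell_b\geq0\text{ for all }b\neq a\}.
\]
Expanding the logarithm as in \cite{PR}, we get
\begin{equation}\label{series}
G_a(x):=\frac1{(2\pi\ii)^n}\int_{T_a}\log\Big(\frac f{x_az^a}\Big)\Omega
=\sum_{\ell\in\Lambda_a}\frac{(-1)^{\ell_a+1}(-\ell_a-1)!}{\prod_{b\neq a}\ell_b!}\,x^\ell .
\end{equation}
We will use three elementary facts about this series.
\begin{itemize}
\item Every $\ell\in\Lambda_a$ has $\ell_a\leq-2$.
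\item Every $\ell\in\Lambda_a$ is supported on $Q(a)$. In particular $G_a=0$ for a vertex.
\item If $a$ is interior to $\Delta$, then some $\ell\in\Lambda_a$ has $\ell_b>0$ for all $b\neq a$, and hence $\Lambda_a$ generates $L$.
\end{itemize}

\begin{lemma}\label{mirrormap}
Let $\ell\in L$ be supported on dominant points. There is a unique $\delta_\ell\in V(f)$ whose Leray tube is $-\sum\ell_aT_a$. It satisfies
\[
d\log\per(\delta_\ell)=\sum_a\ell_a\,d\big(\log x_a+G_a(x)\big).
\]
\end{lemma}

\begin{proof}
The tube map identifies $H_d(Z_f)$ with the kernel of $H_n(T\setminus Z_f)\to H_n(T)$. This kernel contains $\sum\ell_aT_a$ because $\sum\ell_a=0$. If $\eta$ is an invariant $d$-form on $T$, then
\[
-2\pi\ii\int_{\delta_\ell}\eta=\sum\ell_a\int_{T_a}d\log f\wedge\eta=\sum\ell_a\int_{T_a}d\log z^a\wedge\eta=0
\]
because $\sum\ell_aa=0$. So $\delta_\ell\in V(f)$. By \eqref{derivative} and the residue formula,
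\[
d\log\per(\delta_\ell)=(2\pi\ii)^{-n}\sum_{a,b}\ell_a\Big(\int_{T_a}\frac{z^b}f\,\Omega\Big)dx_b ,
\]
which is the stated expression.
\end{proof}

\subsection{Monodromy of periods in an arbitrary degeneration}

Let $D^*=\{s\in\C^m:0<|s_i|<\varepsilon\}$, where $\varepsilon$ may be decreased freely. A \emph{degeneration} is a holomorphic map $D^*\to U$, $s\mapsto f_s$, such that each coefficient is either identically zero or of the form
\[
x_a=s^{e_a}u_a(s),
\]
with $e_a\in\Z^m$ and $u_a$ holomorphic and nonzero at $s=0$. Points with zero coefficient are ignored in this subsection. For a height function $w=(w_a)$ put
\[
\Pi_w=\conv\{(a,w_a)\}+\R_{\geq0}(0,1)\subset\R^n\times\R .
\]
For $\beta\in\R^m$ let $w(\beta)_a=\langle e_a,\beta\rangle$. Let $A(\beta)$ be the set of $a$ such that $(a,w(\beta)_a)$ lies on a compact face of $\Pi_{w(\beta)}$.

If $\delta\in V(f_s)$ is invariant under $\pi_1(D^*)$, then $\per(\delta)$ is a holomorphic map $D^*\to\C^*$. Let $\nu(\delta)\in\Z^m$ be its vector of winding numbers. For example, if $\ell$ is supported on points that are dominant throughout $D^*$, then $\delta_\ell$ is invariant and Lemma \ref{mirrormap} gives
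\begin{equation}\label{winding}
\nu(\delta_\ell)=\sum\ell_ae_a .
\end{equation}

The next theorem makes no assumption on the singularities of the limit.

\begin{theorem}\label{tropical}
For every degeneration, every invariant class $\delta$ and every $\beta\in\Z^m_{>0}$, the vector $\nu(\delta)$ lies in the $\Q$-span of $\{e_a:a\in A(\beta)\}$.
\end{theorem}

\begin{proof}
Let $b\in\Z^m$ be orthogonal to these $e_a$. We must show that $\langle\nu(\delta),b\rangle=0$.

\emph{Step 1.} Put $w=w(\beta)$, and let $X$ be the normal toric variety of the polyhedron $\Pi_w$, with open torus $j:T\times\C^*\to X$. The last coordinate $\tau$ extends to a proper map $X\to\C$. Its zero fibre is the union of the orbits corresponding to the compact faces of $\Pi_w$. The monomials $\xi_a=\tau^{w_a}z^a$ generate a line bundle on $X$, and $\xi_a$ vanishes on the zero fibre if $a\notin A(\beta)$. Let
\[
i:\ Z_0=\Big\{\tau=0,\ \sum_{a\in A(\beta)}u_a(0)\xi_a=0\Big\}\hookrightarrow X .
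\]
This is a compact subvariety. It contains no orbit, because on each orbit in the zero fibre its equation is a nonempty sum of distinct characters with nonzero coefficients.

For $|\lambda|=1$ and $s=\tau^\beta\lambda^b$ we have
\[
f_s=\sum_{a\in A(\beta)}u_a(s)\xi_a+\sum_{a\notin A(\beta)}\lambda^{\langle e_a,b\rangle}u_a(s)\xi_a .
\]
Let $\mathcal N$ be a neighbourhood of $Z_0$ in $X$. By properness, for small $t>0$ the projection $(z,\tau,\lambda)\mapsto(z,\tau)$ maps
\[
\mathcal Z_t=\{(z,\tau,\lambda):\ |\tau|=t,\ |\lambda|=1,\ f_{\tau^\beta\lambda^b}(z)=0\}
\]
into $\mathcal N\cap(T\times\C^*)$.

\emph{Step 2.} We claim that $\Omega\wedge d\tau/\tau$ is exact on $\mathcal N\cap(T\times\C^*)$ for some $\mathcal N$. We have
\[
\varinjlim_{\mathcal N}H^{n+1}\big(\mathcal N\cap(T\times\C^*);\Q\big)=H^{n+1}(Z_0,i^*Rj_*\Q).
\]
By \cite{Sai}, this group carries a mixed Hodge structure. The restriction map from $H^{n+1}(T\times\C^*)$ and the spectral sequences used below respect it.

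Let $O$ be an orbit of codimension $c$ in $X$. Then $R^qj_*\Q|_O$ is a sum of copies of $\Q(-q)$, and it is zero for $q>c$. Also $\dim(Z_0\cap O)\leq n-c$. Therefore the groups $H^p_c(Z_0\cap O,R^qj_*\Q)$ have weights at most $2(n-c)+2c=2n$. Filtering $Z_0$ by orbits, we see that $H^{n+1}(Z_0,i^*Rj_*\Q)$ has weights at most $2n$. But $H^{n+1}(T\times\C^*)$ is pure of weight $2n+2$, so the restriction map is zero. This proves the claim.

\emph{Step 3.} The space $\mathcal Z_t$ is a fibre bundle over a real $2$-torus, and its fibres have no homology in degree $d+1$. So the invariant class $\delta$, placed in $E^2_{2,d}$ of the Serre spectral sequence, lifts to a class $\Gamma\in H_{n+1}(\mathcal Z_t)$. The intersection $\Gamma_1$ of $\Gamma$ with $\{\tau=t\}$ is the cycle swept out by $\delta$ over the circle $|\lambda|=1$.

By Stokes' theorem, $\int_{\Gamma_1}\Omega$ is, up to sign, the increment of $\int_\gamma\Omega$ around this circle, where $\partial\gamma=\delta$. Hence
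\[
\int_\Gamma\Omega\wedge\frac{d\tau}\tau=\pm(2\pi\ii)^{n+1}\langle\nu(\delta),b\rangle .
\]
For small $t$ the left side vanishes by Steps 1 and 2.
\end{proof}

\subsection{Large complex structure limits}

Let $\mathcal K\subset\R^{A^*}$ be the set of height functions, zero at the normalized vertices, for which every $(a,w_a)$ is a vertex of $\Pi_w$. It is a nonempty open convex cone. Its closure consists of the $w$ for which every $(a,w_a)$ lies on a compact face.

\begin{definition}
A \emph{large complex structure limit} is a degeneration with $m=r$, given by nonzero algebraic functions $x_a$, such that the $e_a$ with $a\in A^*$ form a basis of $\Q^r$ and $w(\beta)\in\mathcal K$ for all nonzero $\beta\in\R^r_{\geq0}$.
\end{definition}

In such a limit every point of $A$ is dominant, and each $G_a$ is a convergent power series in $s$ vanishing at $0$. By \eqref{winding}, the map $\ell\mapsto\delta_\ell$ is injective on $L$. We now describe its image in Hodge-theoretic terms.

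Restrict the family to an arc $s=\tau^\beta$ with $\beta\in\Z^r_{>0}$. Let $M$ be the weight filtration of the limit mixed Hodge structure. It is the relative monodromy filtration, so it is determined by $W$ and the monodromy \cite{SZ}. Let $L_S\subset L$ be the lattice of relations supported on $S$.

\begin{proposition}\label{lowest}
In a large complex structure limit, the map $\ell\mapsto\delta_\ell$ induces isomorphisms
\[
L_\Q\cong M_{-2d}V(f)_\Q,\qquad (L_S)_\Q\cong W_{-2d}V(f)_\Q .
\]
\end{proposition}

\begin{proof}
Take $X$ as in the previous proof. Each $a\in A$ gives a torus fixed point of $X$, and this point is not in the closure of the family of hypersurfaces. Near it, the nearby fibre of the family $T\setminus Z_{f_s}$ retracts onto the torus $T_a$. Restriction from $T$ is an isomorphism on cohomology, so the stalk of the nearby cycles in degree $n$ is $\Q(-n)$.

Restriction to this stalk is a morphism of mixed Hodge structures \cite{Sai}. Hence evaluation on $T_a$ kills $M_{2n-1}H^n(T\setminus Z_f)$. The residue map $H^n(T\setminus Z_f)\to H^d(Z_f)(-1)$ is surjective and strict, so $\delta_\ell$ kills $M_{2d-1}PH(f)$. This means that $\delta_\ell\in M_{-2d}$.

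The limit Hodge structure on $PH(f)$ has types in $[0,d]^2$. So $PH(f)/M_{2d-1}$ is of type $(d,d)$, and its dimension is at most $\dim F^d=r$. This gives the first isomorphism.

The variation $\Gr^W_{2d}$ is of type $(d,d)$ and has finite monodromy. Hence $M$ is pure of weight $2d$ on it, and $W_{-2d}\subset M_{-2d}$. If $\delta_\ell\in W_{-2d}$, then $\delta_\ell$ kills $\omega_a$ for $a\in I$, so $\per(\delta_\ell)$ is independent of these $x_a$. By Lemma \ref{mirrormap}, this forces $\ell_a=0$ for $a\in I$. Finally, $W_{-2d}$ and $(L_S)_\Q$ both have dimension $r-|I|$.
\end{proof}

\section{The Hodge correspondence}\label{sec:corr}

Objects attached to $\Delta'$ will carry a prime. We write $x_S$ and $x_I$ for the two groups of coefficients.

\subsection{Spreading out the isomorphism}

We use the theorem of Bakker, Brunebarbe and Tsimerman \cite[Theorem 1.1]{BBT}. It says that the period map of an admissible variation of graded-polarized integral mixed Hodge structures is an algebraic map to a quasiprojective variety, followed by a closed immersion into the period space.

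\begin{proposition}\label{spread}
Let $x\in U$ be very general. Let $\psi:H(f)\to H(f')$ be a graded-polarized isomorphism, for some $\Delta'$ and $x'\in U'$. Then there are quasi-finite algebraic maps $U\to P\leftarrow U'$ and a smooth irreducible locally closed subvariety $C\subset U\times_PU'$ containing $(x,x')$, with the following properties.
\begin{enumerate}
\item $C$ is \'etale over $U$ and over $U'$.
\item On a finite \'etale cover $\widetilde C$ of $C$, the map $\psi$ extends to an isomorphism of graded-polarized variations.
\end{enumerate}
The varieties $C$ and the extended isomorphisms belong to a countable list depending only on $\Delta$.
\end{proposition}

\begin{proof}
There are countably many $\Delta'$, so we fix one for which an isomorphism exists. Then $r=r'$ by Proposition \ref{batyrev}(2). Apply \cite{BBT} to $U\sqcup U'$, using the full automorphism group of the graded-polarized lattice. This gives $P$. The maps to $P$ are quasi-finite because the local period maps are immersions.

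Remove from $U$ the images of the components of $U\times_PU'$ that do not dominate $U$. Every other component has dimension $r$, so it has a smooth dense open subset $C$ satisfying (1). Remove the image of the complement of $C$ as well.

On the universal cover of $C$ there are countably many flat isomorphisms between the two lattices that respect $W$ and the polarizations. Each of them respects $F$ on a closed analytic subset. Remove the images of those subsets that are proper. At the remaining points every $\psi$ extends over the universal cover. Its orbit under $\pi_1(C)$ is finite, because a graded-polarized integral mixed Hodge structure has a finite automorphism group. This gives (2).
\end{proof}

From now on we fix $C$ and the extended $\psi$. It suffices to prove that $f$ and $f'$ are equivalent on a dense Zariski open subset of $C$, so we may shrink $C$. If (a) holds at one point of $\widetilde C$, it holds everywhere.

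The map $\psi$ acts by $\pm1$ on $\Gr^W_{2n}=H^n(T;\Z)$. Replacing $\psi$ by $-\psi$ if necessary, we have $\psi[\Omega]=[\Omega]$. The transpose $\psi^\vee:V(f')\to V(f)$ then satisfies
\begin{equation}\label{sameperiods}
\per(\psi^\vee\delta')=\per(\delta').
\end{equation}
Let $J=\partial x'/\partial x$ be the Jacobian matrix on $C$. Differentiating $\psi[\Omega]=[\Omega]$ and using \eqref{derivative}, we get
\begin{equation}\label{jacobian}
\psi\Big(\sum\xi_a\omega_a\Big)=\sum(J\xi)_a\,\omega'_a\qquad(\xi\in\C^{A^*}).
\end{equation}
Since $\psi$ preserves $W$, Proposition \ref{batyrev}(3) has the following consequences. We have $|I|=|I'|$, and $\Delta'$ has an interior lattice point. Also, the foliations $x_S=\text{const}$ and $x'_{S'}=\text{const}$ of $C$ coincide. So the fields $\C(x_S)$ and $\C(x'_{S'})$ have the same algebraic closure in $\C(C)$. We denote it by $K$.

\subsection{The correspondence is polynomial}

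\begin{theorem}\label{polynomial}
We have $K[x_I]=K[x'_{I'}]$ inside $\C(C)$.
\end{theorem}

\begin{proof}
Take a general leaf of the foliation, that is, an irreducible component of a general fibre of $x_S$. On it $x_S$ and $x'_{S'}$ take fixed general values. Let $B=\C^I$ and $B'=\C^{I'}$ be the spaces of the remaining coefficients, and let $\widetilde B$ be the normalization of the closure of the leaf in $B\times B'$. We will show that $\widetilde B\to B$ and $\widetilde B\to B'$ are isomorphisms.

\emph{Step 1: both maps are finite.} They are affine, so it suffices to show that they are proper. Suppose that $\widetilde B\to B$ is not proper. Then the leaf contains a punctured algebraic arc along which $x$ is bounded and $x'$ is not. After a ramified cover, the arc lifts to $\widetilde C$. It gives two degenerations with $m=1$.

The orders $e'_a$ vanish on $S'$, and some of them are negative. So $\Pi_{e'}$ has a vertex $(a,e'_a)$ with $e'_a<0$, and this $a$ is dominant near the end of the arc. Choose $\ell\in L'$ with $\ell_a\neq0$, supported on $a$ and the vertices of $\Delta'$. By \eqref{winding} and \eqref{sameperiods},
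\[
\nu(\psi^\vee\delta'_\ell)=\ell_ae'_a\neq0 .
\]
On the other side, all $e_a$ are nonnegative and they vanish at the vertices of $\Delta$. So $e_a=0$ for $a\in A(1)$, and Theorem \ref{tropical} gives $\nu(\psi^\vee\delta'_\ell)=0$. This is a contradiction. The argument for $B'$ is symmetric.

\emph{Step 2: the ramification indices are equal.} Let $D\subset\widetilde B$ be a prime divisor, with ramification indices $h$ over $B$ and $h'$ over $B'$. By Step 1, its images in $B$ and $B'$ are divisors.

By \eqref{jacobian}, the matrix $\partial x'_{I'}/\partial x_I$ is block triangular. Its diagonal blocks $J_k$, $1\leq k\leq d$, are the matrices of $\psi$ on $F^d\Gr^W_{2d-k}$. Since $\psi$ preserves Hodge norms, Proposition \ref{norms} shows that the entries of $J_k$ and $J_k^{-1}$ grow at most logarithmically near a general point of $D$. These entries are rational functions, so they are regular there. Thus the pullbacks of the standard volume forms of $B$ and $B'$ vanish along $D$ to the same order. That is, $h=h'$.

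\emph{Step 3: the ramification indices are coprime.} Let $K_0$ be the function field of the image of the leaf in $P$. Then $\C(\widetilde B)$ is the compositum of the finite extensions $\C(B)$ and $\C(B')$ of $K_0$. Let $g$ and $g'$ be their ramification indices over $K_0$ for the valuation of $D$. By Abhyankar's lemma, the index of the compositum is $\operatorname{lcm}(g,g')$. So
\[
h=\operatorname{lcm}(g,g')/g\quad\text{and}\quad h'=\operatorname{lcm}(g,g')/g'
\]
are coprime. With Step 2 this gives $h=h'=1$.

By purity of the branch locus, $\widetilde B$ is a connected finite \'etale cover of each of the affine spaces $B$ and $B'$. So both maps are isomorphisms. As this holds for a general leaf, we have $\C(C)=K(x_I)=K(x'_{I'})$, and each of the two sets of coordinates is polynomial in the other over $K$.
\end{proof}

\section{Matching the two Laurent polynomials}\label{sec:match}

\subsection{Matching the large complex structure limits}

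\begin{proposition}\label{cusps}
There is a map $D^*\to\widetilde C$ whose projections to $U$ and $U'$ are both large complex structure limits, and for which $x_a=s^{e_a}$. Moreover, there is an isomorphism $\varphi:L'_\Q\to L_\Q$ with $\psi^\vee\delta'_\ell=\delta_{\varphi\ell}$, and for all $\ell\in L'$,
\begin{equation}\label{key}
\sum_{a\in A'}\ell_a\big(\log x'_a+G'_a(x')\big)=\sum_{a\in A}(\varphi\ell)_a\big(\log x_a+G_a(x)\big)+\text{const}.
\end{equation}
\end{proposition}

\begin{proof}
Choose a nonzero polynomial $R(x)$ such that $\{R\neq0\}\subset U$, such that $\widetilde C$ is finite \'etale over this set, and such that no $x'_a$ vanishes over it. Choose a rational simplicial cone of dimension $r$ in $\mathcal K\cup\{0\}$ on which a single monomial of $R$ has strictly smallest weight. It defines a large complex structure limit $x_a=s^{e_a}$ on which $R\neq0$. After replacing each $s_i$ by a power, this map lifts to $\widetilde C$. The $x'_a$ are then algebraic, holomorphic and nowhere zero on $D^*$. So each is a monomial $s^{e'_a}$ times a unit.

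The classes $(\psi^\vee)^{-1}\delta_\ell$ for $\ell\in L$ are invariant. By \eqref{winding} and \eqref{sameperiods}, their winding vectors span $\Q^r$. Theorem \ref{tropical} then shows that $\{e'_a:a\in A'(\beta)\}$ spans $\Q^r$ for every $\beta\in\Z^r_{>0}$. Only the $r$ vectors $e'_a$ with $a\in A'^*$ can be nonzero. So they form a basis, and $A'(\beta)=A'$.

The linear isomorphism $\beta\mapsto w'(\beta)$ therefore maps the open positive orthant into the closure of $\mathcal K'$, and hence into $\mathcal K'$. After passing to a smaller cone by a monomial substitution, both degenerations are large complex structure limits.

The map $\psi^\vee$ preserves $M$, so Proposition \ref{lowest} gives $\varphi$. Equation \eqref{key} follows from \eqref{sameperiods} and Lemma \ref{mirrormap}.
\end{proof}

\subsection{From leading terms to an equality of mirror maps}

Fix $\beta\in\R^r_{>0}$ with $\Q$-linearly independent entries, and put $v(s^e)=\langle e,\beta\rangle$. Every meromorphic germ at $s=0$ has a unique expansion in monomials whose valuations tend to $+\infty$. A nonzero germ has a unique leading monomial.

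Every monomial in $s$ is a monomial in the $x_a$, $a\in A^*$, with rational exponents. We call the vector of exponents of $x_I$ its \emph{$I$-degree}. Elements of $K$ are killed by $\partial/\partial x_a$ for $a\in I$, so all their monomials have $I$-degree zero.

\begin{proposition}\label{exact}
There are a bijection $\sigma:I'\to I$ and elements $c_a\in K^*$ such that, for all $a\in I'$ and $\ell\in L'$,
\[
x'_a=c_ax_{\sigma a},\qquad(\varphi\ell)_{\sigma a}=\ell_a,\qquad G'_a(x')=G_{\sigma a}(x).
\]
\end{proposition}

\begin{proof}
The leading monomials of the $x'_a$ with $a\in A'^*$ are multiplicatively independent. The $r-|I|$ of them with $a\in S'$ have $I$-degree zero. So the $I$-degrees of the others form an invertible matrix.

It follows that in a polynomial over $K$, either in $x_I$ or in $x'_{I'}$, different terms have different valuations. By Theorem \ref{polynomial}, our matrix and its inverse therefore have nonnegative integer entries. Such a matrix is a permutation matrix. This gives $\sigma$, and we can write
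\[
x'_a=c_ax_{\sigma a}(1+h_a),\qquad v(h_a)>0,
\]
where $c_a$ is the coefficient of $x_{\sigma a}$ in the polynomial $x'_a\in K[x_I]$. Every monomial of $h_a$ has nonzero $I$-degree, and its exponent of $x_{\sigma a}$ is at least $-1$.

By \eqref{key}, the leading monomial of $x'^\ell$ is $x^{\varphi\ell}$. Comparing exponents of $x_{\sigma a}$ gives $(\varphi\ell)_{\sigma a}=\ell_a$. The terms of \eqref{key} indexed by $S$ and $S'$ are independent of $x_I$, and so are the $c_a$. The forms $\ell\mapsto\ell_a$ with $a\in I'$ are linearly independent on $L'$. Hence each series
\[
E_a=\log(1+h_a)+G'_a(x')-G_{\sigma a}(x),\qquad a\in I',
\]
contains only monomials of $I$-degree zero.

Let $\bar x$ be obtained from $x'$ by replacing every $h_b$ by zero. By \eqref{series}, every monomial of $G'_a(\bar x)-G_{\sigma a}(x)$ has exponent at most $-2$ in $x_{\sigma a}$. Suppose that some $h_a$ is nonzero, and choose $a$ with $v(h_a)$ minimal. Each term of $G'_a$ has positive valuation, so
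\[
v\big(G'_a(x')-G'_a(\bar x)\big)>v(h_a).
\]
The leading monomial of $h_a$ therefore cannot cancel in $E_a$. This is impossible, as its $I$-degree is nonzero.

So all $h_a$ vanish. Now every monomial of $E_a$ has exponent at most $-2$ in $x_{\sigma a}$, and hence $E_a=0$.
\end{proof}

It remains to deal with the coefficients on the edges. We prove the following statement separately in the two cases of Theorem \ref{main}.

\begin{proposition}\label{affine}
Assume (a) or (b). There is an injective affine map $\iota:\Z^n\to\Z^n$ with $\iota(A)=A'$ such that, at a general point of $C$, the polynomial $f'$ equals $\sum x_az^{\iota(a)}$ up to a translation of $T$ and a scalar.
\end{proposition}

\subsection{Proof of Proposition \ref{affine} in case (b)}

Let $o\in I$ be an interior point of $\conv(I)$, and let $o'=\sigma^{-1}o$. View $G'_{o'}(x')=G_o(x)$ as an identity of series in $x_I$ with coefficients in $K$. The term of \eqref{series} indexed by $\ell$ has total degree $-\sum_{b\in S}\ell_b$ in $x_I$.

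In total degree zero, the identity says that $\sigma$ matches the elements of $\Lambda'_{o'}$ supported on $I'$ with the elements of $\Lambda_o$ supported on $I$, and that $\prod c_a^{\ell_a}=1$ for all of them. One of these relations is strictly positive on $I\setminus\{o\}$. So they generate the full lattices of relations of $I$ and of $I'$.

Since $I$ generates $\Z^n$, the map $\sigma^{-1}$ extends to an injective affine map $\iota:\Z^n\to\Z^n$. On a general leaf the $c_a$ are nonzero constants satisfying all the relations of $I'$. A translation and a rescaling of $f'$ therefore make them all equal to $1$.

Let $f_I=\sum_{a\in I}x_az^a$. For $b\in\Z^n$, let $\Phi_b(x_I)$ be the constant term in $z$ of $z^b/f_I$, expanded as a geometric series around the monomial $z^o$. Every monomial $x^m$ of $\Phi_b$ satisfies $\sum m_aa=-b$, so different $\Phi_b$ have no monomial in common. Each $\Phi_b$ is nonzero, because $I-o$ generates $\Z^n$ as a semigroup.

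In total degree $-1$, the identity $G'_{o'}(x')=G_o(x)$ reads
\[
\sum_{b\in\iota^{-1}(S')}x'_{\iota(b)}\Phi_b=\sum_{b\in S}x_b\Phi_b .
\]
Hence $\iota(S)\subset S'$ and $x'_{\iota(b)}=x_b$ for $b\in S$. Since $|A|=|A'|$, we get $\iota(A)=A'$. \qed

\subsection{Proof of Proposition \ref{affine} in case (a)}

Let $S^\circ$ be the set of points of $S$ that are not vertices. Put $X_a=x_ae^{G_a}$.

\emph{Step 1: the edges.} Consider an edge with lattice points $a_0,\dots,a_m$. In the large complex structure limit, its zeros can be ordered so that $|\rho_1|\ll\dots\ll|\rho_m|$. For $b=a_j\in S^\circ$, the series $G_b$ involves only this edge. Integrating over a circle between $|\rho_j|$ and $|\rho_{j+1}|$ gives
\begin{equation}\label{edge}
X_b=x_{a_m}\prod_{i>j}(-\rho_i),\qquad
e^{-G_b}=\frac{\mathsf e_{m-j}(\rho_1,\dots,\rho_m)}{\rho_{j+1}\cdots\rho_m},
\end{equation}
where $\mathsf e_k$ is the $k$-th elementary symmetric polynomial.

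Let $\alpha_b\in L_S$ be the relation with entries $1,-2,1$ at $a_{j-1},a_j,a_{j+1}$. Up to a common sign, the tube over $\epsilon_j$ is $T_{a_j}-T_{a_{j-1}}$. So the roots are the classes $\pm\delta_\ell$, where $\ell$ is a sum of consecutive $\alpha_b$ on one edge. By \eqref{rootperiod} and Lemma \ref{mirrormap}, we have $\per(\delta_{\alpha_b})=\rho_j/\rho_{j+1}$.

The positive roots are those whose periods tend to zero. By (a) and \eqref{sameperiods}, the map $\varphi$ preserves them. It therefore preserves the simple roots and the Dynkin diagram. So $\sigma$ extends to a bijection $S'^\circ\to S^\circ$ with $\varphi\alpha'_b=\alpha_{\sigma b}$, which maps each edge to an edge, possibly reversing its direction.

The second expression in \eqref{edge} depends only on the ratios $\rho_i/\rho_{i+1}$, and it is compatible with reversing the edge. Hence $G'_b(x')=G_{\sigma b}(x)$ for $b\in S'^\circ$. Together with Proposition \ref{exact}, this reduces \eqref{key} to
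\begin{equation}\label{reduced}
x'^\ell=\chi(\ell)\,x^{\varphi\ell}\prod_{b\in S'^\circ}e^{\mu_b(\ell)G_{\sigma b}(x)},\qquad
\mu_b(\ell):=(\varphi\ell)_{\sigma b}-\ell_b .
\end{equation}
Here branches of the logarithms are fixed, and $\chi:L'\to\C^*$ is a character.

\emph{Step 2: $\mu_b$ vanishes on $L'_{S'}$.} Let $b=a_j\in S^\circ$. There is a loop in $U$ which exchanges $\rho_j$ and $\rho_{j+1}$ and fixes all other zeros on all edges, because the general fibres of $x_S$ on $U$ are connected. Continuation along this loop multiplies $X_b$ by $\rho_j/\rho_{j+1}=X^{\alpha_b}$, and it fixes $X_a$ for the other $a\in S$.

By Lemma \ref{mirrormap} and Proposition \ref{lowest}, the monodromy of this loop on $W_{-2d}\cong(L_S)_\Q$ is the reflection $\ell\mapsto\ell+\ell_b\alpha_b$. Monodromy preserves the definite form $(\ ,\ )$ dual to the polarization of $\Gr^W_{2d}$. Therefore
\[
\ell_b=-2(\ell,\alpha_b)/(\alpha_b,\alpha_b)\qquad(\ell\in L_S).
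\]
The same formula holds for $\Delta'$. Since $\varphi:(L'_{S'})_\Q\to(L_S)_\Q$ is an isometry, the claim follows.

\emph{Step 3: $\mu_b$ vanishes on $L'$.} Let $o$ be an interior lattice point of $\Delta'$, and let $\ell\in\Lambda'_o$. In the identity $G'_o(x')=G_{\sigma o}(x)$, take the part with the same $I$-degree as $x'^\ell$. On the right this is a Laurent polynomial in $x$. On the left it is a finite nonempty sum over the $\lambda\in\Lambda'_o$ with $\lambda-\ell\in L'_{S'}$. By Step 2, the last factor of \eqref{reduced} is the same for all these $\lambda$, while the monomials $x^{\varphi\lambda}$ are distinct. Consequently
\[
\prod_{b\in S'^\circ}X_{\sigma b}^{\mu_b(\ell)}
\]
is a rational function of fractional powers of the $x_a$.

Fix $b$ and write $\sigma b=a_j$. Use the zeros on the edges as variables, and continue this identity to a general point with $\rho_j=\rho_{j+1}$. No $x_a$ vanishes there. Near that point, the fractional powers of the $x_a$ and of all other $X_{\sigma b'}$ are symmetric in $\rho_j$ and $\rho_{j+1}$. By \eqref{edge}, no nonzero power of $X_{\sigma b}$ is symmetric. So $\mu_b(\ell)=0$. The claim follows because $\Lambda'_o$ generates $L'$.

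\emph{Step 4: the polytope.} We now have $x'^\ell=\chi(\ell)x^{\varphi\ell}$. Compare coefficients in $G'_o(x')=G_{\sigma o}(x)$, using \eqref{series} and $(\varphi\ell)_{\sigma o}=\ell_o$. We find that $\varphi(\Lambda'_o)=\Lambda_{\sigma o}$ and
\[
\chi(\ell)\prod_{a\in A\setminus\{\sigma o\}}(\varphi\ell)_a!=\prod_{a\in A'\setminus\{o\}}\ell_a!\qquad(\ell\in\Lambda'_o).
\]
Both polytopes have interior lattice points, so none of the linear forms here is zero. They are therefore positive on the interior of the cone spanned by $\Lambda'_o$. By Lemma \ref{factorials}, $\chi=1$ and there is a bijection $\iota:A\to A'$ with $(\varphi\ell)_a=\ell_{\iota(a)}$.

This bijection identifies the lattices of relations. As $A$ generates $\Z^n$, it extends to an injective affine map $\Z^n\to\Z^n$. The ratios $x'_{\iota(a)}/x_a$ define a character of $\Z^{A'}/L'\subset\Z^{n+1}$. Any extension of this character to $\Z^{n+1}$ gives the required translation and scalar. \qed

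\subsection{Proof of Theorem \ref{main}}

By Propositions \ref{spread} and \ref{affine}, it only remains to see that $\iota$ is an automorphism of $\Z^n$. The lattices $H(f)$ and $H(f')$ have the same rank. By Proposition \ref{batyrev}(1), the polytopes $\Delta$ and $\Delta'=\iota(\Delta)$ have the same volume. So $\det\iota=\pm1$. \qed

\appendix

\section{Hodge norms near the discriminant}

This appendix supplies the estimate used in Theorem \ref{polynomial}. Fix general values of $x_S$, and let $B=\C^I$.

\begin{proposition}\label{norms}
Let $x^0$ be a general point of a prime divisor in $B$, with local equation $t$. Let $1\leq k\leq d$. There is a constant $c>0$ such that, for nondegenerate $x$ near $x^0$, the Hodge norm on $\Gr^W_{2d-k}$ satisfies
\[
c\,|\xi|^2\leq\Big\|\sum_{\dim Q(a)=k+1}\xi_a\omega_a\Big\|_x^2\leq c^{-1}\big(1+\big|\log|t|\big|\big)\,|\xi|^2 .
\]
\end{proposition}

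\begin{proof}
\emph{Step 1: reduction to an integral.} Let $R$ be the morphism of polarized variations in Proposition \ref{batyrev}(4). The endomorphism $R^*R$ is flat, so its eigenvalues are constant. The kernel of $R$ meets $F^d$ trivially, so it is orthogonal to $F^d$. Thus $R$ changes Hodge norms on $F^d$ by a bounded factor. It therefore suffices to estimate, for each face $Q$ of dimension $k+1$, the integral
\[
\int_{Z_Q}|\eta|^2,\qquad\eta=\operatorname{Res}\frac{p\,\Omega_Q}{f_Q},\qquad p=\sum_{Q(a)=Q}\xi_az^a ,
\]
where $\Omega_Q$ is the invariant volume form of $T_Q$. We may assume $|\xi|=1$.

\emph{Step 2: the singularities at $x^0$.} For any face $Q_1$, the polynomials for which $Z_{Q_1}$ is singular form an irreducible set, whose closure is the cone over the dual of a projective toric variety. If this is a hypersurface, its general member has only ordinary double points \cite[Chapter 1]{GKZ}. So worse singularities occur in codimension at least two in the space of all coefficients, and hence in the general fibre $B$. Thus at $x^0$ all $Z_{Q_1}$ have at most ordinary double points. They are smooth for edges, since $x_S$ is general.

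\emph{Step 3: the lower bound.} At $x^0$ the polynomial $f_Q$ is reduced. It does not divide $p$, whose Newton polytope lies in the relative interior of $Q$. So $\eta$ is nonzero on a relatively compact open subset of the smooth locus of $Z_Q$. This persists for nearby $(x,\xi)$, and the unit sphere is compact.

\emph{Step 4: the upper bound.} Take a smooth toric compactification of $T_Q$ whose fan refines the normal fan of $Q$. Since $p$ is supported in the relative interior of $Q$, the form $\eta$ is locally the residue of a holomorphic top form divided by a local equation $F$ of the closure of $Z_Q$. By compactness, it suffices to bound the integral near each point of this closure at $x^0$.

The point lies on an orbit which projects onto $T_{Q_1}$ for a face $Q_1\subset Q$, and on this orbit $F$ is a unit times $f_{Q_1}$. If the point lies over a smooth point of $Z_{Q_1}$, the local integral is bounded. Otherwise $m=\dim Q_1\geq2$, and the Morse lemma with parameters gives local coordinates $(u,y)$ in which
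\[
F=u_1^2+\dots+u_m^2+g(y,x).
\]
Here $g(0,x)$ vanishes only where $Z_{Q_1}$ is singular, so it is a unit times a power of $t$.

For fixed $y$, the integral of $|du_1\cdots du_m/dF|^2$ over a bounded part of the quadric is $O(1+|\log|g||)$. Indeed, by scaling, a dyadic shell of radius $\varrho\gtrsim|g|^{1/2}$ contributes $O(\varrho^{2m-4})$. The function $\log|g|$ is plurisubharmonic in $y$ and bounded above. By the sub-mean value inequality, the integral of $|\log|g||$ over a polydisc in $y$ is $O(1+|\log|g(0,x)||)$. This is the required bound.
\end{proof}

\section{An identity of factorials}

\begin{lemma}\label{factorials}
Let $\Lambda$ be the set of points of a lattice $L$ in a nonempty open convex cone. Let $\lambda_1,\dots,\lambda_p$ and $\lambda'_1,\dots,\lambda'_p$ be linear forms with positive integer values on $\Lambda$, and let $\chi:L\to\C^*$ be a character. Suppose that
\[
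\chi(\ell)\prod_i\lambda_i(\ell)!=\prod_i\lambda'_i(\ell)!\qquad\text{for all }\ell\in\Lambda .
\]
Then $\chi=1$, and the two lists of forms agree up to order.
\end{lemma}

\begin{proof}
Fix $\ell\in\Lambda$, and put $m_i=\lambda_i(\ell)$ and $m'_i=\lambda'_i(\ell)$. Dividing the identity for $(N+1)\ell$ by the one for $N\ell$ gives
\[
\chi(\ell)\prod_i\prod_{j=1}^{m_i}(m_iN+j)=\prod_i\prod_{j=1}^{m'_i}(m'_iN+j).
\]
This holds for all $N\geq1$, so it is an identity of polynomials in $N$. The largest roots of the two sides are $-1/\max m_i$ and $-1/\max m'_i$, so the two maxima agree. Cancel the corresponding factors and repeat. We find that $(m_i)$ is a permutation of $(m'_i)$ and that $\chi(\ell)=1$.

The set $\Lambda$ is not contained in a finite union of proper subspaces, so one permutation works for all $\ell$. Since $\Lambda$ generates $L$, we get $\chi=1$.
\end{proof}

\begin{thebibliography}{99}

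\bibitem{ACGK} M. Akhtar, T. Coates, S. Galkin, A. Kasprzyk, \emph{Minkowski polynomials and mutations}, SIGMA 8 (2012), 094.

\bibitem{BBT} B. Bakker, Y. Brunebarbe, J. Tsimerman, \emph{Quasiprojectivity of images of mixed period maps}, J. Reine Angew. Math. 804 (2023); arXiv:2006.13709.

\bibitem{Bat} V. Batyrev, \emph{Variations of the mixed Hodge structure of affine hypersurfaces in algebraic tori}, Duke Math. J. 69 (1993), 349--409.

\bibitem{CKYZ} T.-M. Chiang, A. Klemm, S.-T. Yau, E. Zaslow, \emph{Local mirror symmetry: calculations and interpretations}, Adv. Theor. Math. Phys. 3 (1999), 495--565.

\bibitem{DKh} V. Danilov, A. Khovanskii, \emph{Newton polyhedra and an algorithm for computing Hodge--Deligne numbers}, Math. USSR-Izv. 29 (1987), 279--298.

\bibitem{Don} R. Donagi, \emph{Generic Torelli for projective hypersurfaces}, Compositio Math. 50 (1983), 325--353.

\bibitem{DT} R. Donagi, L. Tu, \emph{Generic Torelli for weighted hypersurfaces}, Math. Ann. 276 (1987), 399--413.

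\bibitem{DK11} C. Doran, M. Kerr, \emph{Algebraic K-theory of toric hypersurfaces}, Commun. Number Theory Phys. 5 (2011), 397--600.

\bibitem{GKZ} I. Gelfand, M. Kapranov, A. Zelevinsky, \emph{Discriminants, resultants, and multidimensional determinants}, Birkh\"auser, 1994.

\bibitem{Gie} J. Giesler, \emph{Jacobian rings and the infinitesimal Torelli theorem}, arXiv:2601.17765.

\bibitem{GHK} M. Gross, P. Hacking, S. Keel, \emph{Moduli of surfaces with an anti-canonical cycle}, Compositio Math. 151 (2015), 265--291.

\bibitem{HK} T. Hayama, A. Kanazawa, \emph{Degenerating Hodge structure of one-parameter family of Calabi--Yau threefolds}, arXiv:1409.4098.

\bibitem{HIV} K. Hori, A. Iqbal, C. Vafa, \emph{D-branes and mirror symmetry}, arXiv:hep-th/0005247.

\bibitem{KM} Y. Konishi, S. Minabe, \emph{Local B-model and mixed Hodge structure}, Adv. Theor. Math. Phys. 14 (2010), 1089--1145.

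\bibitem{Lutz} W. Lutz, \emph{A generic Torelli theorem for certain log Calabi--Yau threefolds}, arXiv:2412.06925.

\bibitem{PR} M. Passare, H. Rullg\aa rd, \emph{Amoebas, Monge--Amp\`ere measures, and triangulations of the Newton polytope}, Duke Math. J. 121 (2004), 481--507.

\bibitem{Sai} M. Saito, \emph{Mixed Hodge modules}, Publ. Res. Inst. Math. Sci. 26 (1990), 221--333.

\bibitem{SZ} J. Steenbrink, S. Zucker, \emph{Variation of mixed Hodge structure I}, Invent. Math. 80 (1985), 489--542.

\bibitem{St} J. Stienstra, \emph{Resonant hypergeometric systems and mirror symmetry}, in: Integrable systems and algebraic geometry, World Scientific, 1998, 412--452.

\bibitem{Usui} S. Usui, \emph{Torelli-type problems}, Sugaku Expositions 13 (2000), 17--38.

\bibitem{Voi99} C. Voisin, \emph{A generic Torelli theorem for the quintic threefold}, in: New trends in algebraic geometry, Cambridge Univ. Press, 1999.

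\bibitem{Voi22} C. Voisin, \emph{Schiffer variations and the generic Torelli theorem for hypersurfaces}, Compositio Math. 158 (2022), 89--122.

\end{thebibliography}
\end{document}
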